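\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}

\title{Non-local ergodic components of the Liouville measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_M$ be a symplectomorphism with a chaotic sea $E$, that is, an ergodic component of positive volume without zero Lyapunov exponents. Let $F_N$ be a slower symplectomorphism of a closed manifold $N$, for instance an integrable twist map. We prove that a typical small $C^r$ coupling of the two maps has a single ergodic component of the \emph{Liouville measure} which contains nearly all of $E\times N$. Up to a finite period, this component has the Kolmogorov property. The dimensions are arbitrary and no global partial hyperbolicity is assumed.

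The main tool is a criterion that transfers ergodicity from the scattering maps of a normally hyperbolic manifold, which has zero volume, to the set of all points homoclinically related to it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

KAM theory shows that the Liouville measure of a smooth symplectic map can be robustly non-ergodic. It says nothing about the orbits that lie off the invariant tori. In dimension four or more the tori do not separate the phase space. The chaotic layers between them are expected to merge into large regions, each of which is explored by almost every one of its orbits.

The simplest model of this picture is \emph{thick layer diffusion} \cite{Chi79,TLL79}. A map with a chaotic sea is weakly coupled to an integrable map. Before the coupling, the product of the sea with the integrable factor splits into a continuum of ergodic components, labelled by the actions. After the coupling, the sea should act as a source of noise on the actions, and these components should fuse into one.

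Rigorous results in this setting concern sets of zero volume. A horseshoe in the first factor gives rise to a normally hyperbolic lamination. This lamination carries drifting orbits \cite{GT17} and robustly transitive sets \cite{NP12}. Recently Paradela \cite{Par26} proved that its natural measure is typically ergodic when the second factor is a surface. In this paper we prove that the fusion takes place for the Liouville measure itself.

\subsection{Direct products with a chaotic sea}
Let $M$ and $N$ be closed connected symplectic manifolds of positive dimension, and let $F_M$ and $F_N$ be $C^\infty$ symplectomorphisms of them. We write
\[
X=M\times N,\qquad F=F_M\times F_N,\qquad \dim M=2u,\qquad \dim X=2d .
\]
Every symplectic manifold carries a compatible metric and its normalized Liouville measure $\vol$. We assume the following.
\begin{enumerate}[label={[H\arabic*]}]
\item\label{H1} \emph{Chaotic sea.} $F_M$ has an invariant set $E$ of positive volume on which it is ergodic and has no zero Lyapunov exponent. We denote the smallest positive exponent by $\chi$.
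\item\label{H2} \emph{Slow factor.} The rate $\Theta=\lim_n \frac1n\log\sup\|DF_N^n\|$ satisfies $10\,\Theta<\chi$.
\end{enumerate}
Nothing is assumed about $F_M$ outside $E$, where it may have elliptic islands. The hyperbolicity on $E$ need not be uniform. Condition \ref{H2} is automatic when the derivatives of $F_N^n$ grow polynomially.

\subsection{Random Hamiltonian unfoldings}\label{sec:noise}
Our perturbations are typical with respect to an explicit probability measure on $C^r$ Hamiltonian diffeomorphisms. It is a nonlinear analogue of a random wavelet series.

Fix an integer $r\ge100$, a finite Darboux atlas of $X$ and a small $s_0>0$. For each radius $s\in\{s_0,s_0/2,s_0/4,\dots\}$ choose finitely many coordinate balls $B=B(z_B,s)$ such that the concentric balls of radius $s/4$ cover $X$. We require that these balls can be sorted into a number of \emph{layers} independent of $s$, each made of disjoint balls. Let $\vartheta$ be a smooth function supported in the unit ball of $\mathbb R^{2d}$ and equal to one on the ball of radius $3/4$.

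To each $B$ attach a polynomial $P_B$ of degree at most two, without constant term. All coefficients are independent and uniform in $[-1,1]$. We write $\omega=(P_B)_B$. Let $\Phi_B^\delta$ be the time-$\delta$ map of the Hamiltonian
\[
s^{r+3}\,(\vartheta P_B)\big((z-z_B)/s\big).
\]
Let $h_{\delta,\omega}$ be the composition of all the $\Phi_B^\delta$, layer after layer, with larger radii acting first. A layer is $O(\delta s^2)$-close to the identity in $C^r$. Hence the composition converges, and $h_{\delta,\omega}$ is $O(\delta)$-close to the identity in $C^r$, uniformly in $\omega$.

Given a coupling $H\in C^\infty(X)$ with Hamiltonian flow $\Phi_H^\eps$, we study the unfolding
\begin{equation}\label{eq:unfolding}
g=F_{\eps,\delta,\omega}=F\circ\Phi_H^\eps\circ h_{\delta,\omega}.
\end{equation}
The parameter $\omega$ is drawn only once. Thus $g$ is a single deterministic symplectomorphism.

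\subsection{Main results}

\begin{thmx}\label{thmA}
Let $F$ satisfy \ref{H1}--\ref{H2}. For every $H$ in an open and dense subset of $C^\infty(X)$ there is $\rho>0$ with the following property. Given $\nu>1$ and $\eta>0$, let $\eps>0$ be small enough and let $\eps^\nu\le\delta\le\rho\eps$. Then, with probability at least $1-\eta$, the map \eqref{eq:unfolding} has an invariant set $\cE$ of positive volume such that:
\begin{enumerate}
\item The Liouville measure restricted to $\cE$ is ergodic. Moreover, $\cE$ splits into finitely many cyclically permuted sets, on each of which the return map has the Kolmogorov property.
\item $\vol\big((E\times N)\setminus\cE\big)<\eta$.
\item The support of $\vol|_\cE$ projects onto the whole of $N$.
\end{enumerate}
\end{thmx}

In particular, along almost every orbit in $\cE$, the $N$-coordinate visits any given measurable set $U\subset N$ with frequency at least $\vol(E)\vol(U)-\eta$. The choice $\delta=\rho\eps$ turns \eqref{eq:unfolding} into a one-parameter family with a random direction.

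\subsubsection*{The standard map coupled to rotators}
The Chirikov standard map has positive metric entropy for all large parameters \cite{OAI26,Sli26}. By Pesin's theorem \cite{Pes77} it then satisfies \ref{H1}. Take for $F_N$ any number of free rotators $(\theta,I)\mapsto(\theta+I,I)$ on $\mathbb T^{2}$. Theorem \ref{thmA} gives thick layer diffusion in this model: a set of volume close to $\vol(E)$ lies in one ergodic component, and almost every orbit in it comes arbitrarily close to every value of the actions.

\subsubsection*{Almost ergodicity}
Every closed oriented surface carries a Bernoulli diffeomorphism satisfying \ref{H1} with $E=M$ \cite{Kat79}. In this case $\cE$ has volume greater than $1-\eta$.

\subsubsection*{Products of regular maps}
A smooth area-preserving map with a non-hyperbolic periodic point is a $C^\infty$ limit of maps with positive metric entropy \cite{BT19}. Applying Theorem \ref{thmA} to these approximations gives the following result, in which both factors may be integrable.

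\begin{cor}
Let $M$ be a surface, let $F_M$ have a non-hyperbolic periodic point, and let $\Theta=0$. For every finite $r$, the product $F_M\times F_N$ is a $C^r$ limit of symplectomorphisms that have an absolutely continuous ergodic measure of positive entropy whose support projects onto $N$.
\end{cor}

\subsection{Comparison with previous literature}

\subsubsection*{Works on measures with large support}
Nassiri and Pujals \cite{NP12} obtained ergodic measures whose supports contain large transitive sets. Paradela \cite{Par26} proved ergodicity of the natural measure on a lamination by reducing it to an iterated function system built from the scattering maps. We follow him in looking for ergodicity in the scattering maps, but we use it to control a set of positive volume.

The hypotheses are not comparable. The result of \cite{Par26} needs only a horseshoe in $M$ and holds for real-analytic perturbations. We need a chaotic sea, and our random term has finite smoothness. On the other hand, we need neither $\dim N=2$ nor an elliptic point in $N$.

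\subsubsection*{Works on criteria for ergodicity}
When $F_M$ is Anosov and dominates $F_N$, the product is partially hyperbolic and ergodicity can be approached through accessibility \cite{BW10}. Without a global splitting, the closest result is the criterion of F.~Rodriguez Hertz, J.~Rodriguez Hertz, Tahzibi and Ures \cite{HHTU11}. It says that the points homoclinically related to a hyperbolic periodic orbit form one ergodic component. That component has no zero exponents, whereas we have no lower bound on the exponents along $N$. Theorem \ref{thmB} below replaces the periodic orbit by a normally hyperbolic manifold, and it needs no such bound.

\subsubsection*{Works on random compositions}
DeWitt and Dolgopyat \cite{DD25} used pseudodifferential operators to obtain stable ergodicity of random compositions; see also \cite{DDZ26}. Proposition \ref{prop:ifs} is a soft argument in the same spirit, suited to maps close to the identity. Noise that is renewed at each iterate is known to produce Lyapunov exponents in maps with elliptic islands \cite{BXY17}. Our perturbation is frozen, so an orbit meets the same random coefficients again and again. Dealing with these returns is the purpose of Section \ref{sec:exp}.

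\subsection{Extensions of Theorem \ref{thmA}}
We do not know whether the random term can be removed or made real-analytic. It enters only through Proposition \ref{prop:exp}, and the other steps hold for $\delta=0$ as well. We obtain no rate of mixing on $\cE$, and we do not show that the exponents along $N$ are non-zero. The constants $10$ and $100$ have not been optimized.

\section{Definitions, strategy and proof of Theorem \ref{thmA}}

The sea $E$ is homoclinically related to a periodic point $p$. The manifold $\{p\}\times N$ is normally hyperbolic and survives the coupling. We show that the points whose strong invariant manifolds cross those of its continuation form one ergodic component. We then show that most points of $E\times N$ have this property.

\subsection{Strong Pesin manifolds}\label{sec:pesin}
Let $g$ be a $C^3$ symplectomorphism of $X$, with Lyapunov exponents $\lambda_1(z)\ge\dots\ge\lambda_{2d}(z)$. Put
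\[
\cL_k(g)=\int(\lambda_1+\dots+\lambda_k)\,d\vol=\inf_n\frac1n\int\log\|{\wedge^k}Dg^n\|\,d\vol .
\]
Let $\cR$ be the set of regular points with $\lambda_u>\lambda_{u+1}$. Note that $\lambda_{u+1}\ge0$, since $u<d$. Through each $z\in\cR$ pass $u$-dimensional strong unstable and strong stable manifolds $W^{uu}(z)$ and $W^{ss}(z)$. They correspond to the $u$ largest and the $u$ smallest exponents.

We use the following classical facts \cite{Pes76,PS89,BP07}. After removing an invariant null set, $\cR$ is a countable union of compact \emph{Pesin blocks}. On each block the local leaves have uniform size, are uniformly $C^2$, and vary continuously in the $C^1$ topology. The holonomy along the leaves of a block between two transversals is absolutely continuous. Its Jacobian is bounded above and below, and it tends to one as the transversals approach each other in the $C^1$ topology.

We also use \cite[Theorem B]{LY85}. Every set $A$ in the Pinsker $\sigma$-algebra of $(g,\vol)$ agrees, up to a null set, with a union $A^u$ of whole unstable manifolds and with a union $A^s$ of whole stable manifolds. Invariant sets belong to this $\sigma$-algebra, and the Kolmogorov property means that it is trivial.

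\subsection{The ergodic homoclinic class of a normally hyperbolic manifold}
Let $\Lambda\cong N$ be a symplectic normally hyperbolic invariant manifold of $g$, of codimension $2u$, and let $T=g|_\Lambda$. The wave maps $\pi^{s}:W^s(\Lambda)\to\Lambda$ and $\pi^u:W^u(\Lambda)\to\Lambda$ are the projections along the stable and unstable fibers. We assume the following.
\begin{enumerate}[label={[A\arabic*]}]
\item\label{A1} \emph{Bunching.} A neighbourhood $V$ of $\Lambda$ has $C^1$ coordinates $(\xi,\zeta,y)\in\mathbb B^u\times\mathbb B^u\times N$ in which $W^s_{\rm loc}=\{\xi=0\}$, $W^u_{\rm loc}=\{\zeta=0\}$, and both wave maps are given by $y$. There are $\lambda<1<\alpha$ with $\alpha^2\lambda<1$ such that $T^{\pm1}$ is $\alpha$-Lipschitz and
\[
|\zeta(gz)|\le\lambda|\zeta(z)|,\qquad |\xi(z)|\le\lambda|\xi(gz)|\qquad\text{whenever } z,gz\in V.
\]
\item\label{A2} \emph{Homoclinic channels.} $W^s(\Lambda)$ and $W^u(\Lambda)$ meet transversally along manifolds $\Gamma_0,\dots,\Gamma_m$, and both wave maps send each $\Gamma_i$ diffeomorphically onto $\Lambda$. The \emph{scattering maps} are $S_i=\pi^s\circ(\pi^u|_{\Gamma_i})^{-1}$.
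\item\label{A3} \emph{Ergodic scattering.} A measurable subset of $\Lambda$ that is invariant under all the maps $S_0^{-1}S_i$ has zero or full measure.
\end{enumerate}
Let $\cH^u$ be the union of the leaves $W^{uu}(z)$, $z\in\cR$, that have a transverse intersection with $W^s(\Lambda)$. Let $\cH^s$ be the union of the leaves $W^{ss}(z)$ that have a transverse intersection with $W^u(\Lambda)$. Both sets are invariant.

\begin{thmx}\label{thmB}
Assume \ref{A1}--\ref{A3}, and suppose that $\cH^u$ and $\cH^s$ have positive volume. Then they coincide up to a null set. The restriction of $(g,\vol)$ to this set has the Kolmogorov property, and its support contains $\Lambda$.
\end{thmx}

Theorem \ref{thmB} is proved in Section \ref{sec:B}.

\subsection{Ergodicity of the scattering maps}
We say that $C^2$ Hamiltonian vector fields $Z_1,\dots,Z_m$ on $N$ \emph{span jets} if, at every point, their $1$-jets span the space of $1$-jets of Hamiltonian vector fields.

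\begin{prop}\label{prop:ifs}
If $Z_1,\dots,Z_m$ span jets, there is $\rho_0>0$ with the following property. Let $0<\eps<\rho_0$, and let $Q_i(y)=\exp_y(Y_i(y))$ with $\|Y_i-\eps Z_i\|_{C^1}\le\rho_0\eps$. Then every measurable set invariant under all the $Q_i$ has zero or full measure.
\end{prop}

By Katok's theorem (\cite{Kat80}; see also \cite{ACW21,HHTU11}), $F_M$ has a hyperbolic periodic point $p$ with three properties. Its exponents have modulus at least $0.9\chi$. It has transverse homoclinic points. For almost every $x\in E$, the manifolds $W^u(x)$ and $W^s(x)$ cross, respectively, the stable and unstable manifolds of the orbit of $p$ transversally. We fix such a point and denote its period by $n_0$.

\begin{prop}\label{prop:typ}
For $H$ in an open and dense subset of $C^\infty(X)$ there is $\rho>0$ such that, for all small $\eps>0$, all $0\le\delta\le\rho\eps$ and all $\omega$, the map $g^{n_0}$ and the continuation $\Lambda$ of $\{p\}\times N$ satisfy \ref{A1}--\ref{A3}.
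\end{prop}

Both propositions are proved in Section \ref{sec:ifs}.

\subsection{Persistence of the chaotic sea}
In the $C^1$ topology, an arbitrarily small perturbation can destroy non-uniform hyperbolicity \cite{Boc02}. The next result shows that this is unlikely along \eqref{eq:unfolding}.

\begin{prop}\label{prop:exp}
Fix $H$, $\nu>1$ and $k\le d$. Then $\cL_k(F_{\eps,\delta,\omega})\to\cL_k(F)$ in probability as $\eps\to0$, uniformly in $\eps^\nu\le\delta\le\eps$.
\end{prop}

Persistence of the exponents forces the strong manifolds to remain large. In the next statement, $\cH^u$ and $\cH^s$ are defined for $g^{n_0}$ and $\Lambda$.

\begin{prop}\label{prop:leaves}
For every $\eta>0$ there is $\gamma_0>0$ such that, if $\eps,\delta<\gamma_0$ and $\cL_u(g)>\cL_u(F)-\gamma_0$, then
\[
\vol\Big((E\times N)\setminus\bigcup_{0\le j<n_0}g^j\cH^{\star}\Big)<\eta\qquad\text{for }\star=u,s .
\]
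\end{prop}

These two propositions are proved in Sections \ref{sec:exp} and \ref{sec:leaves}.

\subsection{Proof of Theorem \ref{thmA}}
Take $H$ and $\rho\le1$ from Proposition \ref{prop:typ}. We may assume $\eta<\vol(E)$. By Proposition \ref{prop:exp}, the hypothesis of Proposition \ref{prop:leaves} holds with probability at least $1-\eta$ when $\eps$ is small. In that event $\cH^u$ and $\cH^s$ have positive volume, so Theorem \ref{thmB} applies to $g^{n_0}$.

The sets $g^j\cH^u$ are therefore ergodic components of $g^{n_0}$ with the Kolmogorov property. Any two of them are equal or disjoint up to a null set. Their union $\cE$ satisfies (1) and (2). It satisfies (3) because $\Lambda$ is a graph over $N$. \qed

\section{From the scattering maps to the Liouville measure: proof of Theorem \ref{thmB}}\label{sec:B}

We begin with a consequence of \ref{A1}. If $v$ is tangent to a stable fiber and $v'$ is tangent to $W^s(\Lambda)$, then $\|Dg^nv\|\,\|Dg^nv'\|\to0$, so the symplectic form vanishes on $(v,v')$. Counting dimensions, the stable fibers are the kernel of the symplectic form on $W^s(\Lambda)$. The same holds for $W^u(\Lambda)$. Hence sections of the wave maps are symplectic, and the $S_i$ preserve the symplectic volume $dy$ of $\Lambda$, as $T$ does (compare \cite{DLS08}).

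Every statement in this section has a symmetric version, obtained by passing to $g^{-1}$.

\subsection{Traces}
The \emph{stable trace} $\cT^s\subset W^u(\Lambda)$ is the set of transverse intersections of $W^u(\Lambda)$ with leaves $W^{ss}(z)$, $z\in\cR$. It is invariant under $g$. Its part in the interior of $W^u_{\rm loc}$ is a countable union of \emph{pieces}. A piece is a compact set $K$ with a continuous family of discs $D_w\ni w$, $w\in K$, which are transverse to $W^u_{\rm loc}$ and which some fixed iterate of $g$ maps into the local leaves of one Pesin block. We write $y_w=y(w)$, $dw=d\xi\,dy$, and
\[
\varphi_K(y)=\mathrm{Leb}\{\xi:(\xi,0,y)\in K\}.
\]
The unstable trace $\cT^u\subset W^s(\Lambda)$ and its pieces are defined symmetrically.

By absolute continuity and Fubini's theorem, a measurable union of leaves contained in $\cH^s$ has a measurable trace. It has zero volume if and only if this trace has zero measure in $W^u(\Lambda)$.

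Let $N^s$ be the set of $y\in N$ whose unstable fiber meets $\cT^s$ in a set of positive measure. It is $T$-invariant, and it has positive measure because $\vol(\cH^s)>0$.

\begin{lem}\label{lem:rec}
Let $\psi\ge0$ be a bounded measurable function on $N$. If $\int_K\psi(T^{-n}y_w)\,dw\to0$ for every piece $K$ of $\cT^s$, then $\psi=0$ almost everywhere on $N^s$.
\end{lem}

\begin{proof}
The integral equals $\int\psi\cdot\varphi_K\circ T^n\,dy$. Averaging in $n$ gives $\int\psi\,\varphi_K^*\,dy=0$, where $\varphi_K^*$ is the Birkhoff average of $\varphi_K$. The function $\varphi_K^*$ is positive almost everywhere on the $T$-orbit of $\{\varphi_K>0\}$. Countably many of these orbits cover $N^s$.
\end{proof}

\subsection{An inclination lemma in measure}
An \emph{entrance} is a pair $(W,\pi)$ of the following kind. The manifold $W\subset V$ is a $C^1$ graph $\zeta=\sigma(\xi,y)$ over a neighbourhood of $\{0\}\times N$. The map $\pi:W\to N$ is $C^1$ and restricts to a diffeomorphism on $W\cap\{\xi=0\}$. We denote by $R$ the diffeomorphism of $N$ such that $y=R\circ\pi$ on $W\cap\{\xi=0\}$. We shall use two examples.
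\begin{itemize}
\item $W=\{\zeta=\zeta_0\}$ and $\pi=y$. Here $R=\mathrm{id}$.
\item $W$ is a neighbourhood of $g^{l}\Gamma_i$ in $W^u(\Lambda)$ and $\pi=\pi^u$. The integer $l$ is fixed so that $g^l\Gamma_i\subset W^s_{\rm loc}$ for all $i$. Here $R=R_i:=T^lS_iT^{-l}$.
\end{itemize}
After shrinking $V$, the graph transform \cite{HPS77} gives two facts. First, for large $n$ the manifold $g^nW$ contains a graph $W_n$ over $\mathbb B^u\times N$ whose first $n$ preimages lie in $V$, and $W_n\to W^u_{\rm loc}$ in $C^1$. Second, the local preimages under $g^n$ of the manifolds $\{\xi=\xi^*\}$ are graphs over $(\zeta,y)$ which converge to $W^s_{\rm loc}$ in $C^1$, uniformly in $\xi^*$.

Given a piece $K$ of $\cT^s$ and a large $n$, define
\[
P_n:K\to W,\qquad P_n(w)=g^{-n}(D_w\cap W_n).
\]
The point $P_n(w)$ lies on the strong stable leaf through $g^{-n}w$, and this leaf is transverse to $W$ there.

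\begin{lem}\label{lem:passage}
The image of $dw$ under $w\mapsto\big(\xi(g^nP_nw),\pi(P_nw)\big)$ has a density bounded independently of $n$. In particular, preimages under $P_n$ of null subsets of $W$ are null. Moreover, for every bounded measurable $\psi$ on $N$,
\begin{equation}\label{eq:passage}
\int_K\big|\psi(\pi P_nw)-\psi(R^{-1}T^{-n}y_w)\big|\,dw\longrightarrow0 .
\end{equation}
\end{lem}

\begin{proof}
The holonomy $w\mapsto g^nP_nw\in W_n$ has Jacobian bounded above and below in the coordinates $(\xi,y)$. Now fix $\xi^*$ and let $\Sigma=W_n\cap\{\xi=\xi^*\}$. This manifold is $C^1$-close to $\{\xi^*\}\times\{0\}\times N$, and $g^{-n}\Sigma$ is $C^1$-close to $W\cap\{\xi=0\}$. Both limits are symplectic. Hence the symplectic volumes of $\Sigma$ and of $g^{-n}\Sigma$ are uniformly comparable to $dy$, in the coordinates $y$ and $\pi$ respectively. Since $g^{-n}$ is symplectic, the map $y\mapsto\pi$ that it induces has Jacobian bounded above and below. This proves the first claim. The second follows because $(\xi\circ g^n,\pi)$ is $C^1$ and so sends null sets to null sets.

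Let $(\xi_j,\zeta_j,y_j)=g^jP_nw$ for $0\le j\le n$. Then $|\xi_j|\le C\lambda^{n-j}$ and $|\zeta_j|\le C\lambda^j$. We have $y\circ g=T\circ y$ on $\{\xi=0\}\cup\{\zeta=0\}$, so
\[
\dist(y_{j+1},Ty_j)\le C\min\{|\xi_j|,|\zeta_j|\}\le C\lambda^{n/2}.
\]
In addition, $\dist(y_n,y_w)$ and $\dist(y_0,R\pi P_nw)$ are $O(\lambda^n)$. Therefore
\[
\dist(R\pi P_nw,\,T^{-n}y_w)\le Cn\alpha^n\lambda^{n/2}\longrightarrow0 .
\]
This gives \eqref{eq:passage} for continuous $\psi$. Both maps appearing in \eqref{eq:passage} send $dw$ to measures with uniformly bounded densities. The general case follows by approximation in $L^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\emph{Step 1: $N^s$ has full measure.} Use the entrance at $g^l\Gamma_i$ and the function $\psi=\mathbf 1_{N\setminus N^s}$. The points $P_nw$ belong to $\cT^s$, and the part of $\cT^s$ over $N\setminus N^s$ is null. Hence $\psi(\pi^uP_nw)=0$ for almost every $w$. By \eqref{eq:passage} and Lemma \ref{lem:rec}, $R_i^{-1}N^s\subset N^s$ up to a null set. Since $R_i$ preserves $dy$, equality holds. As $N^s$ is $T$-invariant, it is invariant under every $S_i$, and \ref{A3} applies.

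\smallskip
From now on $A$ is a set in the Pinsker $\sigma$-algebra, with saturated versions $A^u$ and $A^s$.

\smallskip
\emph{Step 2: on the traces, membership in $A$ depends only on the base point.} Let $K$ be a piece of $\cT^s$ and put $\theta_n(w)=\mathbf 1_{A^s}(g^{-n}w)$. Let $K'\subset W^s_{\rm loc}$ be a piece of $\cT^u$ on which $\mathbf 1_{A^u}$ takes a constant value $c$. We claim that
\begin{equation}\label{eq:labels}
\int_K\varphi_{K'}(T^{-n}y_w)\,|\theta_n(w)-c|\,dw\longrightarrow0 .
\end{equation}

Consider the point $z=P_n(w)$ for the entrance $\{\zeta=\zeta_0\}$, and let $\zeta_0$ vary as well. Describe $z$ by the triple $(\zeta_0,y_0,\xi^*)=(\zeta(z),y(z),\xi(g^nz))$, as in the Shilnikov coordinates of \cite{GT17}. By Lemma \ref{lem:passage}, whose bound is uniform in $\zeta_0$, the measure $d\zeta_0\,dw$ induces a bounded density on these triples. In particular $z$ almost surely avoids the null set $A^u\triangle A^s$. Thus
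\[
\mathbf 1_{A^u}(z)=\mathbf 1_{A^s}(z)=\theta_n(w)\qquad\text{for almost every }(\zeta_0,w).
\]

For fixed $\xi^*$, the points $z$ lie on a graph over $(\zeta,y)$ which tends to $W^s_{\rm loc}$ in $C^1$. The unstable discs of $K'$ cut this graph along a set whose $(\zeta,y)$-projection we call $K_n'$. The set $K_n'$ lies in a shrinking neighbourhood of the compact set $K'$. Its measure tends to that of $K'$, because the Jacobian of the holonomy tends to one. Hence the measure of $K'\setminus K_n'$ tends to zero, uniformly in $\xi^*$.

If $(\zeta_0,y_0)\in K_n'$, then $\mathbf 1_{A^u}(z)=c$. It follows that
\[
\iint\mathbf 1_{K'}(\zeta_0,y_0)\,|\theta_n(w)-c|\,dw\,d\zeta_0\longrightarrow0 .
\]
By \eqref{eq:passage}, applied for each $\zeta_0$, we may replace $y_0$ by $T^{-n}y_w$. This proves \eqref{eq:labels}.

Now take two such pieces $K_0'$ and $K_1'$, with $c=0$ and $c=1$. Adding the two limits \eqref{eq:labels}, we see that $\psi=\min\{\varphi_{K_0'},\varphi_{K_1'}\}$ satisfies the hypothesis of Lemma \ref{lem:rec}. By Step 1, $\psi=0$ almost everywhere. By inner regularity, $\mathbf 1_{A^u}$ therefore agrees almost everywhere on $\cT^u\cap W^s_{\rm loc}$ with a function of $\pi^s$. Applying this to the sets $g^jA$ extends the conclusion to all of $\cT^u$. By symmetry, there is a measurable $\phi:N\to\{0,1\}$ such that
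\[
\mathbf 1_{A^s}=\phi\circ\pi^u\qquad\text{almost everywhere on }\cT^s.
\]

\emph{Step 3: $\phi$ is constant.} For the entrance at $g^l\Gamma_i$ we have $\phi(\pi^uP_nw)=\theta_n(w)$ for almost every $w$. The right-hand side does not depend on $i$. By \eqref{eq:passage}, the function $|\phi\circ R_i^{-1}-\phi\circ R_0^{-1}|$ satisfies the hypothesis of Lemma \ref{lem:rec}, so it vanishes almost everywhere. Thus $\phi\circ T^l$ is invariant under every $S_0^{-1}S_i$, and it is constant by \ref{A3}.

\smallskip
\emph{Step 4: conclusion.} By Step 3, either $A^s$ or its complement has null trace. Hence $A\cap\cH^s$ has zero or full volume in $\cH^s$, which is the Kolmogorov property.

Next take $A=A^s=\cH^s$. Step 2 uses only that $A^s$ is saturated by strong leaves, so it applies, and now $\theta_n=1$. By \eqref{eq:labels} and Lemma \ref{lem:rec}, every piece $K'$ with $c=0$ is null. The set $A^u$ can be chosen invariant, so $\cH^u\subset\cH^s$ up to a null set. The opposite inclusion is symmetric.

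Finally, let $O$ be an open set meeting $\Lambda$. By Step 1 and Lemma \ref{lem:rec}, there are a piece $K$ and arbitrarily large $n$ such that $g^{-n}K\cap O$ has positive measure in $W^u(\Lambda)$. The strong stable discs through this set fill a subset of $O\cap\cH^s$ of positive volume. \qed

\section{Ergodicity of the scattering maps: proof of Propositions \ref{prop:ifs} and \ref{prop:typ}}\label{sec:ifs}

\subsection{Proof of Proposition \ref{prop:ifs}}
Suppose that the statement fails. Then there are $\eps_k\to0$, maps $Q_{i,k}$ with $\|Y_{i,k}-\eps_kZ_i\|_{C^1}=o(\eps_k)$, and functions $\phi_k\in L^2(N)$ of mean zero and norm one such that $\phi_k\circ Q_{i,k}=\phi_k$ for all $i$.

Testing this identity against a smooth function $\psi$ gives $\int\phi_k\,Z_i\psi\to0$. The $Z_i$ span $TN$, so every weak limit of $\phi_k$ is constant, and hence zero. After passing to a subsequence, there is therefore a microlocal defect measure \cite{Ger91}. This is a probability measure $\mu$ on the cosphere bundle $S^*N$ such that
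\[
\langle B\phi_k,\phi_k\rangle\longrightarrow\int b\,d\mu
\]
for every classical pseudodifferential operator $B$ of order zero with principal symbol $b$.

\smallskip
\emph{The measure $\mu$ is invariant.} Fix $i$ and drop it from the notation. The isotopy $Q^t(y)=\exp_y(tY_k(y))$ is generated by a field $U_t$ with $\|U_t-\eps_kZ\|_{C^1}=o(\eps_k)$. Put $\phi^t=\phi\circ(Q^t)^{-1}$. For smooth $\phi$,
\begin{equation}\label{eq:comm}
\langle B\phi^t,\phi^t\rangle-\langle B\phi,\phi\rangle=\int_0^t\big\langle\big([U_v,B]+(\operatorname{div}U_v)B\big)\phi^v,\phi^v\big\rangle\,dv .
\end{equation}
Calder\'on's commutator theorem \cite{Cal65} gives $\|[U,B]\|_{L^2\to L^2}\le C_B\|U\|_{C^1}$ for every vector field $U$. So \eqref{eq:comm} extends to $\phi\in L^2$, and its right-hand side is $O(\eps_k)\|\phi\|^2$.

Let $Z'$ be a smooth field that is $C^1$-close to $Z$. The operator $[Z',B]$ has order zero and principal symbol $\widehat{Z'}b$, where the hat denotes the lift to $S^*N$. By the last estimate, applied to this operator,
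\[
\langle[Z',B]\phi_k^v,\phi_k^v\rangle=\langle[Z',B]\phi_k,\phi_k\rangle+O(\eps_k).
\]
Now take $\phi=\phi_k$ and $t=1$ in \eqref{eq:comm}. The left-hand side vanishes. Divide by $\eps_k$, use $\operatorname{div}Z=0$, and let $k\to\infty$. We obtain $|\int\widehat{Z'}b\,d\mu|\le C_B\|Z-Z'\|_{C^1}$, and hence $\int\widehat Zb\,d\mu=0$. Thus $\mu$ is invariant under the lifted flow of every linear combination of the $Z_i$.

\smallskip
\emph{No such measure exists.} The linear symplectic group acts transitively on directions, so the fields $\widehat Z_i$ span the tangent bundle of the connected manifold $S^*N$. Any point can therefore be moved to any other by a $\mu$-preserving diffeomorphism with uniformly bounded bi-Lipschitz constant. A covering argument shows that $\mu$ is comparable to the Riemannian volume. Hence the Jacobians of all $\mu$-preserving diffeomorphisms are uniformly bounded.

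However, some combination of the $Z_i$ vanishes at a given point and has linear part $\mathrm{diag}(I,-I)$ there. Its lifted flow has a fixed point at which the Jacobian grows exponentially. This is a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:typ}}
Let $e$ be the dimension of the space of $1$-jets of Hamiltonian fields at a point of $N$, and let $m=e+\dim N$. Choose transverse homoclinic points $q_0,\dots,q_m\in W^s(p)\cap W^u(p)$ on distinct orbits.

The exponents of $p$ exceed $9\Theta$ in modulus. So $\{p\}\times N$ is normally hyperbolic for $F^{n_0}$, with rates satisfying $\alpha^8\lambda<1$. The manifolds $\{q_i\}\times N$ are homoclinic channels whose scattering maps are the identity.

The family \eqref{eq:unfolding} is $C^{r-1}$ in $(\eps,\delta,z)$, with bounds uniform in $\omega$. We use the persistence theory of \cite{HPS77,DLS08}. The manifold $\Lambda$, its local stable and unstable manifolds, the wave maps and the channels persist, and they are at least $C^4$ jointly with the parameters, with uniform bounds. This gives \ref{A2}. For \ref{A1}, straighten $W^s_{\rm loc}$ and $W^u_{\rm loc}$, and then take $\pi^u(\xi,0,\pi^s(0,\zeta,y))$ as the new coordinate $y$.

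The Melnikov formula of \cite{DLS08} states that $\partial_\eps S_i$ at $\eps=\delta=0$ is, up to a common sign, the Hamiltonian field $Z_i'$ of
\[
K_i(y)=\sum_{j\in\mathbb Z}\Big(H(F_M^jq_i,F_N^jy)-H(F_M^jp,F_N^jy)\Big).
\]
Therefore, in $C^1$ and uniformly in $\omega$,
\[
S_0^{-1}S_i=\mathrm{id}+\eps Z_i+O(\eps^2+\delta),\qquad Z_i=\pm(Z_i'-Z_0').
\]
If the $Z_i$ span jets, then Proposition \ref{prop:ifs} gives \ref{A3} for small $\rho$ and $\eps$.

It remains to see that this condition on $H$ is open and dense. By \ref{H2} the series converges in $C^3$ and depends continuously on $H$, which gives openness. For density, let $\beta_i$ be a bump function on $M$ that equals one at $q_i$ and vanishes at all other points of the orbits of $p,q_0,\dots,q_m$. Adding $\sum_{i\ge1}\beta_i(x)\psi_i(y)$ to $H$ adds an arbitrary smooth function $\psi_i$ to $K_i$. The $e\times m$ matrices of rank less than $e$ have codimension $m-e+1>\dim N$. By Thom's transversality theorem, the $Z_i$ span jets for suitable arbitrarily small $\psi_i$. \qed

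\section{Persistence of the exponents: proof of Proposition \ref{prop:exp}}\label{sec:exp}

Exponents drop when the expansion along one stretch of an orbit is cancelled along the next. If the point joining the two stretches is isolated on the orbit, a single random coefficient makes cancellation unlikely. We show that the remaining points are so repetitive that they carry almost no expansion. Perturbing at isolated points of an orbit is an idea taken from Kaloshin and Hunt \cite{KH07}. The use of Yomdin's theory to bound the expansion of Lebesgue-typical points by their complexity appears in Burguet's work \cite{Bur20}.

Throughout, $\eps$ is small and $C$ denotes constants that depend only on $F$, $H$ and the choices of Section \ref{sec:noise}. The maps $g^{\pm1}$ are $e^L$-Lipschitz. The point $x_0$ is distributed according to $\vol$, independently of $\omega$, and $\PP$ is the joint law. We set
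\[
x_j=g^jx_0,\qquad a_k(i,j)=\log\|{\wedge^k}Dg^{j-i}(x_i)\|,\qquad L_k(t)=\tfrac1t\,\mathbb E\,a_k(0,t).
\]
For $k\le d$ the function $a_k$ is subadditive, and $0\le a_k\le ka_1$. We say that a time $l$ is \emph{$\ell$-isolated} in a set $I$ of times if $\dist(x_l,x_i)>e^{-\ell}$ for all $i\in I\setminus\{l\}$.

\subsection{Logarithmic times}
The first lemma is deterministic. It is a form of the avalanche principle \cite{GS01}.

\begin{lem}\label{lem:AP}
Let $t_0=\lceil\log(1/\delta)\rceil$. For every fixed integer $K\ge1$, we have $L_k(Kt_0)\to\cL_k(F)$ as $\eps\to0$.
\end{lem}

\begin{proof}
Cut $[0,Kt_0]$ into $Q$ blocks of length $\theta=\lfloor Kt_0/Q\rfloor$ and a bounded remainder. Let $A_1,\dots,A_Q$ be the derivatives of $g$ along the blocks. The $C^1$ distance from $g$ to $F$ is $O(\delta^{1/\nu})$. So for a large fixed $Q$, the singular values of $A_l$, $A_{l+1}$ and $A_{l+1}A_l$ agree up to a factor $1+o(1)$ with those along the $F$-orbit of the initial point of block $l$. This point is distributed according to $\vol$.

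By Oseledets' theorem for $F$, the following holds outside a set of probability $o(1)$. The logarithms of the singular values of all the $A_l$ and all the $A_{l+1}A_l$, divided by the lengths $\theta$ and $2\theta$, are within $o(1)$ of a single vector $(\mu_1,\dots,\mu_{2d})$. It suffices to show that the same is then true of $A_Q\cdots A_1$. Passing to a subsequence, we may assume that the vector is fixed.

If $\mu_k>\mu_{k+1}$, then ${\wedge^k}A_l/\|{\wedge^k}A_l\|=v_lw_l^{\top}+O(e^{-c\theta})$ for some unit vectors $v_l,w_l$ and some $c>0$. The information on pairs gives $|\langle w_{l+1},v_l\rangle|=e^{-o(\theta)}$. Multiplying out, we get
\[
\log\|{\wedge^k}(A_Q\cdots A_1)\|=Q\theta\,(\mu_1+\dots+\mu_k+o(1)).
\]
The same formula is trivial for $k=0$ and $k=2d$. For the remaining $k$, subadditivity gives the upper bound. The lower bound follows because the left-hand side is concave in $k$.
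\end{proof}

\subsection{Isolated times}

\begin{lem}\label{lem:iso}
Let $\ell\ge\log(1/\delta)$, $i\le l<j$ and $k\le d$. Let $\mathbf I$ be the event that $l$ is $\ell$-isolated in $[i,j)$. Then
\begin{align}
\PP\big(\mathbf I,\ \dist(x_i,x_j)\le e^{-(r+4)\ell}\big)&\le Ce^{-\ell},\label{eq:push}\\
\PP\big(\mathbf I,\ a_k(i,j)\le a_k(i,l)+a_k(l,j)-C\ell\big)&\le Ce^{-\ell}.\label{eq:kick}
\end{align}
\end{lem}

\begin{proof}
Since $g$ preserves volume, $x_l$ is independent of $\omega$. Choose one of the radii $s$, comparable to a small multiple of $e^{-\ell}$. Apply to $x_l$ the layers of radius greater than $s$. Let $B$ be the first ball of radius $s$ whose concentric quarter contains the resulting point. This choice does not depend on the polynomials of radius $s$. Condition on $x_l$ and on all the polynomials except $P_B$.

When $\Phi_B^\delta$ acts, the image of $x_l$ lies in the concentric half of $B$, where $\Phi^\delta_B$ is affine. Put $\kappa=\delta s^{r+1}$. Write the displacement of that point as $\kappa sv$, and write the linear part of $\Phi_B^\delta$ as $e^{\kappa S}$ with $S\in\mathfrak{sp}(2d)$. The matrix $S$ is given by the quadratic coefficients of $P_B$. For fixed $S$, the vector $v$ is an affine function of the linear coefficients, with determinant close to one. So $(v,S)$ has a bounded density with bounded support.

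The partial compositions defining $h_{\delta,\omega}$ are $2$-bi-Lipschitz. Hence, on $\mathbf I$, no other time in $[i,j)$ is affected by $\Phi_B^\delta$. On $\mathbf I$, the point $x_i$ is therefore determined by the conditioning, and $x_j$ is the image of the displaced point under a fixed volume-preserving map. Since $\kappa s\ge e^{-(r+3)\ell}/C$, we obtain \eqref{eq:push}.

In the same way, on $\mathbf I$ we have $Dg^{j-i}(x_i)=M_2e^{\kappa S}M_1$ in Darboux coordinates. Here $M_1$ is fixed and $M_2$ depends only on $v$. The logarithms of $\|{\wedge^k}M_1\|$ and $\|{\wedge^k}M_2\|$ differ from $a_k(i,l)$ and $a_k(l,j)$ by $O(1)$. Fix $v$. The Cartan decomposition of the symplectic group gives $U_1,U_2\in U(d)$ such that
\[
\|{\wedge^k}(M_2e^{\kappa S}M_1)\|\ge\|{\wedge^k}M_2\|\,\|{\wedge^k}M_1\|\,|q(\kappa S)|,
\]
where $q(S')$ is the leading $k\times k$ minor of $U_2e^{S'}U_1$. The functions $q$ form a compact analytic family, and none of them vanishes identically. Their orders of vanishing on the unit ball are thus bounded, and $\mathrm{Leb}\{|S'|\le1:|q(S')|\le\sigma\}\le C\sigma^c$ for some $c>0$. Rescaling by $\kappa\ge e^{-C\ell}$ gives \eqref{eq:kick}.
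\end{proof}

\subsection{Compressible orbits}
Let $b\ge\log(1/\delta)$ be an integer and put $G=g^b$. Let $\varrho=e^{-C_0b}$. The constant $C_0$ is chosen so that $G$, read in exponential charts rescaled by $\varrho$, has derivatives of orders $2,\dots,r$ bounded by one on the ball of radius $3$.

We say that a point $y$ is \emph{$(n,\mu)$-compressible} if there are points $w_1,\dots,w_\mu\in X$ such that each of $y,Gy,\dots,G^ny$ lies within $\varrho/4$ of some $g^v(w_j)$ with $|v|\le b$.

\begin{lem}\label{lem:yomdin}
For every $Z>0$, the set of $(n,\mu)$-compressible points $y$ with
\[
\log\|DG^n(y)\|\ge\frac1r\sum_{i<n}\log\|DG(G^iy)\|+Z
\]
has volume at most $e^{Cb\mu}(Cb\mu)^{n+1}e^{-Z}$.
\end{lem}

\begin{proof}
Call a curve \emph{bounded} if its derivatives of orders $1,\dots,r$ are at most one. We use Yomdin's lemma \cite{Yom87,Gro87} in the following form. Suppose that a map has derivatives of orders $1,\dots,r$ at most $D\ge1$ on the ball of radius $3$. Consider the part of a bounded curve that lies in the unit ball and is mapped into the unit ball. This part is covered by at most $CD^{1/r}$ reparametrized arcs whose images are bounded curves.

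Let $\mathcal B=\{y:\dist(G^iy,G^ix)\le\varrho\text{ for }0\le i\le n\}$. Apply Yomdin's lemma $n$ times to a coordinate segment in the rescaled chart at $x$. The part of this segment in $\mathcal B$ has an image under $G^n$ of rescaled length at most $C^{n+1}\prod_{i<n}\|DG(G^ix)\|^{1/r}$. On balls of radius $\varrho$, the norm $\|DG\|\ge1$ varies by a bounded factor. Integrating over parallel segments in each coordinate direction, we get
\[
\int_{\mathcal B}\|DG^n(y)\|\prod_{i<n}\|DG(G^iy)\|^{-1/r}\,d\vol(y)\le C^{n+1}.
\]

Now round the points $w_j$ to a net of mesh $\varrho'=e^{-Lb}\varrho/8$, and record a pair $(j,v)$ for each time $i\le n$. Two points with the same record stay within $\varrho$ of each other at these times. Hence the compressible points are covered by at most $e^{Cb\mu}(3b\mu)^{n+1}$ sets $\mathcal B$. Markov's inequality completes the proof.
\end{proof}

\subsection{The inductive step}
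Put $J=\lceil4+4\log_2(r+5)\rceil$. Since $r\ge100$, we have $2J/(r-1)\le2/3$.

\begin{lem}\label{lem:step}
Let $b\ge\log(1/\delta)$ and $m\ge4$ be integers. Let $t$ be a multiple of $b$ with $(m/2)^J\le t/b\le m^J$, and let $\tau=mt$. Then, for $k\le d$,
\[
L_k(t)-L_k(\tau)\le\frac{2k}{r-1}\big(L_1(b)-L_1(t)\big)+C\Big(\frac1m+\frac{\log\tau}{b}+\tau^4e^{-b}\Big).
\]
\end{lem}

\begin{proof}
Let $\ell_0=C_1m^2b$ with $C_1$ large, and set
\[
\ell_q=(r+5)^q\ell_0,\qquad\sigma_q=e^{-\ell_q},\qquad P=\lceil\log_2m^2\rceil,\qquad\ell=\ell_{2P}.
\]
The choice of $J$ gives $\ell\le Cm^{J-2}b\le Ct/m$. In this proof, \emph{isolated} means $\ell$-isolated in $[0,\tau]$. A \emph{$q$-loop} is an interval $[i,j]\subset[0,\tau]$ with $i<j$ and $\dist(x_i,x_j)\le\sigma_q$.

By Lemma \ref{lem:iso}, the following two properties hold outside an event of probability $C\tau^4e^{-b}$.
\begin{enumerate}[label=(\roman*)]
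\item If $q<2P$ and $[i,j]$ is a $(q+1)$-loop, then no time in $[i,j)$ is $(\ell_q+L)$-isolated in $[i,j)$.
\item If $l$ is isolated and $0\le i\le l\le j\le\tau$, then $a_k(i,j)\ge a_k(i,l)+a_k(l,j)-C\ell$.
\end{enumerate}

\emph{Step 1: a non-isolated time has many neighbours.} Call $l'\neq l$ a \emph{$q$-partner} of $l$ if $\dist(x_l,x_{l'})\le\sigma_q$. By (i), every time in a $(q+1)$-loop $[i,j]$ has a $q$-partner in $[i,j]$. Moreover, both endpoints have $q$-partners in the open interval $(i,j)$. For $j$, this follows by applying (i) to $j-1$ and iterating once.

Fix a $2P$-loop $I$, and let
\[
n_q=\min_{l\in I}\#\{l'\in I:\dist(x_l,x_{l'})\le2\sigma_q\}.
\]
Let $q\le2P-2$ and $l\in I$, and let $l'\in I$ be a $q$-partner of $l$ that is closest to it in time. Then $\dist(x_l,x_{l'})>\sigma_{q+1}$. Otherwise $l$ and $l'$ would bound a $(q+1)$-loop, and $l$ would have a closer $q$-partner. So the balls of radius $2\sigma_{q+2}$ about $x_l$ and $x_{l'}$ are disjoint, and both lie in $B(x_l,2\sigma_q)$. Hence $n_q\ge2n_{q+2}$, and the count for $q=0$ is at least $2^P\ge m^2$.

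A non-isolated time $l$ is an endpoint of a $2P$-loop. There are therefore at least $m^2$ times $l'\in[0,\tau]$ with $\dist(x_l,x_{l'})\le2\sigma_0$.

\smallskip
\emph{Step 2: non-isolated stretches are compressible.} For a non-isolated time $l$, let $\mathcal N(l)$ be the family of intervals $[ib,(i+1)b)$ that contain a time $l'\in[0,2\tau]$ with $\dist(x_l,x_{l'})\le\varrho'$. We claim that $\#\mathcal N(l)\ge m^2/2$.

This is clear if the times found in Step 1 lie in distinct intervals. Otherwise two of them are $l'$ and $l'+v$ with $0<v<b$. Then for $0\le nv\le m^2b$,
\[
\dist(x_{l'+nv},x_l)\le4(m^2b+1)e^{Lm^2b}\sigma_0\le\varrho',
\]
provided that $C_1$ is large. The claim follows in this case as well.

Choose a maximal set $\mathcal M$ of non-isolated times whose families $\mathcal N(\cdot)$ are pairwise disjoint. It has at most $\mu=\lceil6t/(mb)\rceil$ elements. Every non-isolated time $l$ shares an interval with some $l^*\in\mathcal M$. Hence
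\[
\dist(x_l,g^vx_{l^*})\le\varrho'+e^{Lb}\varrho'\le\varrho/4\qquad\text{for some }|v|\le b.
\]
Thus, if the times $ib,(i+1)b,\dots,(i+n)b$ are all non-isolated, then $x_{ib}$ is $(n,\mu)$-compressible.

\smallskip
\emph{Step 3: non-isolated stretches expand little.} For an interval $I$ with endpoints in $b\mathbb Z$, define
\[
\Delta(I)=\sum_{[ib,(i+1)b]\subset I}a_1(ib,(i+1)b)-a_1(I).
\]
By subadditivity, $\Delta$ is non-negative and increases with $I$. Apply Lemma \ref{lem:yomdin} with $n\le t/b$ and $Z=Ct(1/m+b^{-1}\log\tau)$, where $C$ is chosen so that the bound of that lemma is at most $e^{-b}$. We discard a further event of probability at most $\tau^2e^{-b}$. Then every such $I\subset[0,\tau]$ of length at most $t$ without isolated times satisfies $a_1(I)\le(a_1(I)+\Delta(I))/r+Z$. This gives
\begin{equation}\label{eq:little}
a_1(I)\le\frac{\Delta(I)}{r-1}+2Z .
\end{equation}

\emph{Step 4: conclusion.} Split $[0,\tau]$ into $m$ blocks $I_1,\dots,I_m$ of length $t$. Let $I_j'\subset I_j$ be the interval between the first and the last isolated time of $I_j$. It is empty if there are none. Cutting at the endpoints of the $I_j'$ and using (ii) and $a_k\ge0$, we get
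\[
a_k(0,\tau)\ge\sum_ja_k(I_j')-2Cm\ell .
\]
The set $I_j\setminus I_j'$ consists of at most two stretches without isolated times. We trim their ends to multiples of $b$ and apply \eqref{eq:little}. This gives
\[
a_k(I_j)\le a_k(I_j')+\frac{2k}{r-1}\Delta(I_j)+C(Z+b).
\]
Now sum over $j$, take expectations and divide by $\tau$. We have $\mathbb E\,\Delta(I_j)=t(L_1(b)-L_1(t))$, and the discarded events contribute $O(\tau^4e^{-b})$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}
Fix $i_0\ge4J$. Let $m_i=(i+i_0)^2$ and $t_{i+1}=m_it_i$, with $t_0$ as in Lemma \ref{lem:AP}. The sequence $L_k(t_i)$ decreases to $L_k(\infty)=\mathbb E\,\cL_k(g)$.

For $i\ge J$, Lemma \ref{lem:step} applies with $b=t_{i-J}$, $t=t_i$ and $m=m_i$. Here $\tau\le m_i^{J+1}b$ and $b\ge4^{i-J}t_0$. So the sum over $i$ of the last two error terms tends to zero with $\eps$. Summing the inequalities, we obtain
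\[
L_k(t_J)-L_k(\infty)\le\frac{2kJ}{r-1}\big(L_1(t_0)-L_1(\infty)\big)+\frac C{i_0}+o(1).
\]
By Lemma \ref{lem:AP} we may replace $L_k(t_J)$ by $\cL_k(F)$ and $L_1(t_0)$ by $\cL_1(F)$. For $k=1$ the coefficient on the right is at most $2/3$, so $\cL_1(F)-L_1(\infty)\le3C/i_0+o(1)$. Substituting this back, and letting $i_0\to\infty$, gives
\[
\liminf_{\eps\to0}\mathbb E\,\cL_k(g)\ge\cL_k(F)\qquad\text{for all }k\le d.
\]
Finally, $\cL_k$ is upper semicontinuous in the $C^1$ topology, so $\cL_k(g)\le\cL_k(F)+o(1)$ for every $\omega$. Together these two bounds give convergence in probability. \qed

\section{Large strong manifolds: proof of Proposition \ref{prop:leaves}}\label{sec:leaves}

We treat $\cH^u$. The case of $\cH^s$ follows by passing to $g^{-1}$, since $\cL_u(g^{-1})=\cL_u(g)$. The principle that continuity of exponents yields uniform Pesin estimates appears in \cite{AB12}. Here an orbit of $g$ may spend long periods away from $E\times N$, so we use only one-sided estimates. We may assume $\eta<1$, and it suffices to prove the bound with $C\eta$ in place of $\eta$.

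\subsection{Good points}
Write $\sigma_1\ge\sigma_2\ge\dots$ for singular values, and let $\gamma=\eta\chi/100$. Almost everywhere on $E\times N$, the map $F$ has $\lambda_u\ge\chi$ and $\lambda_{u+1}\le\Theta$. We can therefore fix a large integer $q$ and a compact set $\mathcal K\subset E\times N$, with $\vol((E\times N)\setminus\mathcal K)<\eta$, such that
\[
\frac1q\int\log\|{\wedge^u}DF^q\|\,d\vol<\cL_u(F)+\gamma\eta
\]
and such that every $z=(x,y)\in\mathcal K$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item At the point $F^{-q}z$ we have $\log\sigma_u(DF^q)>\frac34\chi q$ and $\log\sigma_{u+1}(DF^q)<\frac14\chi q$.
\item The Birkhoff average of $\log\sigma_u(DF^q)$ along the $F^{-q}$-orbit of $z$ exceeds $\frac34\chi q$.
\item The point $x$ is regular for $F_M$, and the transverse intersections of $W^u(x)$ with the stable manifold of the orbit of $p$ accumulate at $x$ within $W^u(x)$.
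\end{enumerate}
Property (c) holds almost everywhere, by the choice of $p$ and recurrence to a Pesin block.

Let $G=g^q$, and let $\cG\subset X$ be the set where $DG$ satisfies the two inequalities in (a). For $g$ close to $F$ we have $G^{-1}\mathcal K\subset\cG$. Let $\bar a_k$ be the Birkhoff average of $\log\|{\wedge^k}DG\|$ under $G$, and put
\[
\Psi=\bar a_u-q(\lambda_1+\dots+\lambda_u)\ge0 .
\]
If $\gamma_0$ is small, then $\int\Psi\le3\gamma\eta q$. On $\cR$ let $E^{uu}$ be the tangent space to $W^{uu}$, and put
\[
\psi=\log\|{\wedge^u}DG\|-\log|\det DG|_{E^{uu}}|\ge0 .
\]
Set $\psi=0$ outside $\cR$. Then $\int\psi\le\int\Psi$.

Write $z_i=G^{-i}z$. We call $z\in\mathcal K$ \emph{good} if $\Psi(z)\le\gamma q$ and, for every $j\ge1$,
\begin{equation}\label{eq:good}
\#\{1\le i\le j:z_i\in\cG\}\ge\eta j,\qquad\sum_{i=1}^j\psi(z_i)\le\gamma qj .
\end{equation}
The maximal ergodic theorem, applied to $\eta-\mathbf 1_\cG$, shows that the first condition in \eqref{eq:good} fails on a subset of $\mathcal K$ of volume at most $\eta$. By the maximal inequality and Markov's inequality, each of the other two conditions fails on a set of volume at most $3\eta$.

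Almost every good point lies in $\cR$. Indeed, $q(\lambda_1+\dots+\lambda_k)\le\bar a_k$ for all $k$. Also, $2\bar a_u-\bar a_{u-1}-\bar a_{u+1}$ is the Birkhoff average of $\log(\sigma_u/\sigma_{u+1})\ge0$. Hence
\[
q(\lambda_u-\lambda_{u+1})\ge\tfrac12\eta\chi q-2\Psi>0 .
\]

\subsection{Discs of uniform size}
Let $z\in\cR$ be good, and suppose that its backward orbit visits some Pesin block infinitely often. This holds almost surely. Define
\[
\alpha_i=\log\sigma_u(DG(z_i))-\psi(z_i),\qquad\beta_i=\log\sigma_{u+1}(DG(z_i))+\psi(z_i).
\]
These numbers are bounded in terms of $F$ and $q$. The conorm of $DG(z_i)$ on $E^{uu}$ is at least $|\det DG|_{E^{uu}}|/\|{\wedge^{u-1}}DG\|=e^{\alpha_i}$. In the same way, the map induced on the quotient by $E^{uu}$ has norm at most $e^{\beta_i}$. Put $a=\eta\chi q/2$. Since $\sigma_u\ge\sigma_{u+1}\ge1$, the inequalities \eqref{eq:good} give
\begin{equation}\label{eq:sums}
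\sum_{i=1}^j\alpha_i\ge aj,\qquad\sum_{l<i\le j}(\beta_i-\alpha_i)\le\frac{aj}{25}\qquad(0\le l\le j).
\end{equation}

\begin{lem}\label{lem:disc}
There are $\varrho,C>0$, depending only on $F$, $q$ and $a$, such that $W^{uu}(z)$ contains a graph of slope at most one over the ball of radius $\varrho$ in $E^{uu}(z)$. Every vector $v$ tangent to this graph satisfies
\begin{equation}\label{eq:contract}
\|DG^{-j}v\|\le Ce^{-(\alpha_1+\dots+\alpha_j)}\|v\|\qquad\text{for all }j\ge1 .
\end{equation}
\end{lem}

\begin{proof}
Let $e_i=e^{-ai/2}$ and
\[
R_j=\varrho\exp\Big(-\sum_{i\le j}(\alpha_i-e_i)\Big)\le C\varrho e^{-aj}.
\]
We work in exponential charts at the points $z_j$, split into $E^{uu}$ and its orthogonal complement. Consider a graph through $z_j$ of radius $R_j$ and slope $\vartheta_j\le1$. Along it, $DG$ is within $O(R_j)$ of the block triangular matrix $DG(z_j)$.

Suppose that $\vartheta_j+R_j\le ce_j$ for a small constant $c$. Then the $E^{uu}$-components of tangent vectors are expanded by at least $e^{\alpha_j-e_j}$. Consequently, the image of the graph contains a graph through $z_{j-1}$ of radius $R_{j-1}$ and slope
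\[
\vartheta_{j-1}\le e^{\beta_j-\alpha_j+e_j}\vartheta_j+CR_j .
\]

Start at a large time $n$ at which $z_n$ lies in the Pesin block. There $W^{uu}(z_n)$ contains a graph of radius $R_n$ and slope $C_zR_n$, with $C_z$ independent of $n$. As long as the smallness condition holds, \eqref{eq:sums} gives
\[
\vartheta_j\le C\sum_{j<i\le n}R_ie^{ai/25}+CC_zR_ne^{an/25}\le C'\varrho e^{-0.9aj}.
\]
Here $C'$ does not depend on $z$ once $n$ is large enough. For small $\varrho$ this bound implies the smallness condition, so the induction continues down to $j=0$. Finally, \eqref{eq:contract} holds because $\sum e_i<\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:leaves}}
We claim that, for $g$ close enough to $F$, every disc given by Lemma \ref{lem:disc} crosses $\bigcup_jg^jW^s(\Lambda)$ transversally. This proves the proposition, because the good points fill $E\times N$ up to volume $8\eta$.

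Suppose that the claim fails. Then there are maps $g_n\to F$ and good points converging to some $z=(x,y)\in\mathcal K$ whose discs $D_n$ have no such crossing. After passing to a subsequence, the $D_n$ converge to a Lipschitz disc $D$ of dimension $u$ centered at $z$.

Pass to the limit in \eqref{eq:contract} for each fixed $j$, and use \eqref{eq:good} and property (b). We find that $F^{-j}$ contracts $D$ at exponential rate at least $\chi/2$. The same holds for every limit of tangent vectors to the $D_n$. Since $\chi/2>\Theta$, these vectors have no component along $N$, and $D\subset W^u(x)\times\{y\}$. For a suitable large $j$, the disc $F^{-j}D$ lies in a local unstable manifold. So $D$ is a neighbourhood of $z$ in $W^u(x)\times\{y\}$.

At any point of $M$, the vectors that tend to zero under backward iteration form an isotropic subspace, which has dimension at most $u$. Along $W^u(x)$ this subspace is therefore the tangent space to $W^u(x)$. It follows that every limit of tangent planes of the $D_n$ is a tangent plane of $D$. That is, $D_n\to D$ in the $C^1$ topology.

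By (c), the interior of $D$ crosses $W^s(F_M^jp)\times N$ transversally for some $j$. Compact parts of this manifold are $C^1$ limits of parts of the stable manifold of $g_n^j\Lambda$. Hence $D_n$ has a transverse crossing for large $n$, which is a contradiction. \qed

\end{document}
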